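\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notn}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Imp}{\operatorname{Imp}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbH}{\mathbb H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\oD}{\overline{\Delta}}
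\newcommand{\dH}{d_{\bbH}}

\title[Local Connectivity at Siegel Boundaries]{Local Connectivity of Polynomial Julia Sets at Siegel Boundaries without Arithmetic Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a polynomial of any degree $d\geq 2$ with a connected Julia set $J_f$, and let $\Delta_f$ be a Siegel disk of any rotation number. We prove that all impressions of $J_f$ meeting $\partial\Delta_f$ are trivial if and only if $\partial\Delta_f$ is a Jordan curve whose cycle contains a critical point. In that case, $J_f$ is locally connected at every point of $\partial\Delta_f$, and $\Delta_f$ lies in no hedgehog. Nothing is assumed about the other critical orbits.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the topology of a polynomial Julia set near the boundary of a Siegel disk. Let $f$ be a polynomial of degree $d\geq 2$. We write $A^\infty_f$ for its basin of infinity, $K_f$ for its filled Julia set, and $J_f=\partial K_f$ for its Julia set.

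When $J_f$ is connected, the B\"ottcher coordinate foliates $A^\infty_f$ by the {\it external rays} $\cR_t$, $t\in\bbR/\bbZ$, and $f(\cR_t)=\cR_{dt}$. The {\it impression} $\Imp(t)\subset J_f$ consists of the limits of points whose angles tend to $t$ and whose potentials tend to $0$. It is {\it trivial} if it is a single point. By Carath\'eodory's theorem, $J_f$ is locally connected exactly when all impressions are trivial. We say that $J_f$ is {\it locally connected at $x$} if $x$ has a basis of connected open neighborhoods in $J_f$.

A {\it Siegel disk} of period $p$ is a Fatou component $\Delta_f$ on which $f^p$ is conformally conjugate to an irrational rotation $z\mapsto e^{2\pi i\rho}z$. A classical argument of Douady and Sullivan (see \cite[\S18]{Mi}) shows that $J_f$ cannot be locally connected unless
\begin{equation}\label{eq:star}
\partial\Delta_f\text{ is a Jordan curve that contains a critical point of }f^p. \tag{$*$}
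\end{equation}
If $\rho$ is of bounded type, then \eqref{eq:star} always holds \cite{Zh1}, and J.~Yang \cite{Ya} proved that $J_f$ is locally connected along $\partial\Delta_f$. He also proved that $\overline{\Delta_f}$ is then the only {\it Siegel continuum}, meaning a compact connected set that contains $\overline{\Delta_f}$ and is mapped injectively into itself by $f^p$. Any other Siegel continuum is called a {\it Siegel hedgehog}.

We show that these results need no hypothesis on $\rho$. The necessary condition \eqref{eq:star} is already sufficient, in every degree.

\begin{thma}[Criterion for local connectivity]
Let $f$ be a polynomial of degree $d\geq 2$ with a connected Julia set, and let $\Delta_f$ be a Siegel disk of $f$. Every impression that meets $\partial\Delta_f$ is trivial if and only if \eqref{eq:star} holds. In that case:
\begin{enumerate}[i)]
\item $J_f$ is locally connected at every point of $\partial\Delta_f$;
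\item every point of $\partial\Delta_f$ is the landing point of an external ray, which is unique unless the orbit of the point contains a critical point;
\item for each $\epsilon>0$, only finitely many components of $K_f\setminus\overline{\Delta_f}$ have diameter greater than $\epsilon$.
\end{enumerate}
\end{thma}

\begin{thmb}[Absence of hedgehogs]
Let $f$ be a polynomial of degree $d\geq2$, and let $\Delta_f$ be a Siegel disk satisfying \eqref{eq:star}. Then no Siegel hedgehog contains $\Delta_f$.
\end{thmb}

Recall that $\rho$ is {\it Herman} if all analytic circle diffeomorphisms with this rotation number are analytically linearizable. All Diophantine numbers are Herman. For such $\rho$, a Jordan Siegel boundary contains a critical point of $f^p$, by a theorem of Ghys (see \cite{CR}). The criterion then takes the following form.

\begin{cor}\label{herman}
Suppose that $J_f$ is connected and that $\rho$ is Herman. Then $J_f$ is locally connected at every point of $\partial\Delta_f$ if and only if $\partial\Delta_f$ is a Jordan curve.
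\end{cor}

It is conjectured that \eqref{eq:star} holds precisely when $\rho$ is Herman (see \cite[Conjecture III]{DLZ}). We do not address that conjecture. Theorem A shows that it is all that is needed to decide, from $\rho$ alone, whether the impressions along a Siegel boundary are trivial. The theorem is necessarily local, since a Cremer point may be present elsewhere in $J_f$.

\subsection{Background}

Petersen \cite{Pe} proved that a quadratic Julia set with a Siegel disk of bounded type is locally connected, and Yampolsky \cite{Yam} gave a second proof through complex a priori bounds. Petersen and Zakeri \cite{PZ} extended the result to rotation numbers $\rho=[a_1,a_2,\ldots]$ with $\log a_n=O(\sqrt n)$. For the same class, Zhang \cite{Zh2} established \eqref{eq:star} in every degree. For quadratic polynomials of high type, \eqref{eq:star} is equivalent to the Herman condition by Shishikura--Yang \cite{SY} and Cheraghi \cite{Ch}. Lim \cite{Li} has announced this equivalence for all quadratic polynomials.

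In higher degree, the orbits of the other critical points may accumulate on the Siegel boundary. Yang \cite{Ya} dealt with them using puzzles and the Kahn--Lyubich Covering Lemma. Wang, Yang, Zhang and Zhang \cite{WYZZ} treated rational maps with Siegel disks of bounded type by hyperbolic contraction, under assumptions that exclude such accumulation. For attracting and parabolic components, the structure of the limbs was described by Roesch and Yin \cite{RY}.

These proofs of local connectivity at Siegel boundaries all pass through a circle model obtained by surgery, which requires an arithmetic condition. Bounds that are independent of $\rho$ were found by Dudko and Lyubich \cite{DLy} in degree two. Dudko, Luo and Zhang \cite{DLZ} recently extended them to polynomials whose critical points all lie on the Siegel boundary. Dudko and Lim \cite{DLi} used the quadratic bounds to control the preimages of the Siegel disk in external coordinates. They also pointed out the main new difficulty in unbounded type: an inverse branch can blow up a small neighborhood of the critical value by an arbitrarily large factor.

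Our proof depends on the preprints \cite{DLy}, \cite{DLZ} and \cite{BCR}. What we take from them is stated in Theorems \ref{pseudo} and \ref{approx} i), and is used only in Section \ref{sec:apriori}.

\subsection{Strategy of proof}

We first show that every polynomial Siegel disk is uniformly separated from its other preimages (Section \ref{sec:apriori}). This is expressed by two inequalities between holomorphic quantities. A maximum principle in parameter space reduces them to the case covered by \cite{DLZ}.

Assuming \eqref{eq:star}, we then uniformize the exterior of the Siegel disk by the upper half-plane, as in the work of Ghys, Herman and P\'erez-Marco \cite{PM}. The inverse of $f$ becomes a circle homeomorphism with finitely many singular points. By the separation inequalities it is quasisymmetric (Section \ref{sec:model}), and it has real a priori bounds (Section \ref{sec:real}).

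The main step is to show that half-disks shrink uniformly when they are pulled back along the circle. The inverse branches are defined near the circle regardless of the other critical orbits. They contract the hyperbolic metric by a definite factor whenever a singular point separates a point from its base on the circle. We prove that this happens often, whatever the rotation number, and deduce that pullbacks of vertical segments at singular points stay nontangential (Section \ref{sec:hyp}). Every blow-up lands near such a segment. This gives an induction over the renormalization levels in which the contraction outweighs the errors (Section \ref{sec:shrink}).

Finally, shrinking forces external rays to land uniformly on $\partial\Delta_f$. These rays cut out small neighborhoods, which yield Theorem A (Section \ref{sec:lc}) and Theorem B (Section \ref{sec:hedgehog}).

\section{A Priori Bounds for Siegel Polynomials}\label{sec:apriori}

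Passing to an iterate, we assume from now on that $\Delta=\Delta_f$ is fixed and has center $0$. This section makes no assumption on $\partial\Delta$.

\begin{thm}[Separation from the other preimages]\label{separation}
For each $d\geq2$ there is a constant $C$ with the following property. Let $\Delta$ be a fixed Siegel disk of a polynomial $f$ of degree $d$. Let $a,b,b'\in\Delta$, and let $w\neq a$ satisfy $f(w)=f(a)$. Let $S$ be a branch of $\sqrt{z-w}$ on $\Delta$. Then
\begin{equation}\label{eq:sep1}
|a-b|\leq C|w-b|
\end{equation}
and
\begin{equation}\label{eq:sep2}
|S(b)-S(b')|\leq C|S(b)+S(b')|.
\end{equation}
\end{thm}

Note that $w\notin\Delta$, because $f$ is injective on $\Delta$. So $S$ exists, and neither right-hand side vanishes. The second inequality says that $\Delta$ cannot almost close up around $w$.

\subsection{Zakeri polynomials}

A rotation number is {\it eventually golden} if $a_n=1$ for all large $n$. A polynomial with such a rotation number is {\it Zakeri} if all its finite critical points lie on $\partial\Delta$.

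\begin{thm}[Pseudo-Siegel bounds; {\cite{DLy}}, {\cite[Theorem A]{DLZ}}]\label{pseudo}
For each $d\geq 2$ there is $K>1$ such that the following holds. If $f$ is a Zakeri polynomial of degree $d$ with an eventually golden rotation number, then $\Delta$ lies in a bounded open $K$-quasidisk that contains no critical value of $f$.
\end{thm}

The quasidisk is the interior of the pseudo-Siegel disk $\widehat Z^{-1}$ of these papers, which is obtained from $\oD$ by filling in parabolic fjords. The absence of critical values is part of its almost invariance under $f$: the fjords are kept away from the critical values, so that $\widehat Z^{-1}$ can be pulled back. See \cite[\S2.1]{DLi} for a summary of the construction in degree two.

\begin{lem}\label{zakeri}
Theorem \ref{separation} holds for Zakeri polynomials with eventually golden rotation numbers.
\end{lem}

\begin{proof}
Let $Z$ be the quasidisk. The inverse of $f|_\Delta$ extends to a conformal map from $Z$ onto a domain $U\supset\Delta$, and $w\notin U$. All constants below depend only on $d$.

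Let $z\neq b$ be any point with $f(z)\in\Delta$. We claim that the point of $\Delta$ with the same image as $z$ is joined to $b$ by an arc $E\subset U$ with $\diam E\leq C_1|z-b|$. Put $r=|z-b|$, and let $M$ be the maximum of $|f-f(b)|$ on $\overline{B(b,r)}$. Since $Z$ is a quasidisk, $f(b)$ and $f(z)$ are joined in $Z$ by an arc of diameter at most $C_0M$. Let $E\subset U$ be its lift, and suppose that $R:=\diam E\geq r$. The capacity of $E$ is at least $R/4$. So the Bernstein--Walsh inequality gives $|f-f(b)|\leq 8^dC_0M$ on $B(b,R)$. By the Schwarz lemma, $M\leq(r/R)8^dC_0M$. This proves the claim.

Taking $z=w$ gives \eqref{eq:sep1}. Now take $z=b'$. If $2C_1|b-b'|\leq|b-w|$, then $E$ stays within $|b-w|/2$ of $b$. As $S$ extends to $U$, the ratio $S(b')/S(b)$ is then the principal square root of a number within $1/2$ of $1$, and \eqref{eq:sep2} follows. Otherwise,
$$
\frac{|S(b)-S(b')|}{|S(b)+S(b')|}=\frac{|S(b)-S(b')|^2}{|b-b'|}\leq\frac{2|b-w|+2|b'-w|}{|b-b'|}\leq 8C_1+2. \qedhere
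$$
\end{proof}

\subsection{A maximum principle}

The idea of reducing an estimate to Zakeri polynomials by a maximum principle is due to Zhang \cite{Zh2}. Buff, Ch\'eritat and Roesch \cite{BCR} carry out such a reduction for the conformal radius. We give a version that applies to our inequalities.

Fix $d$ and an eventually golden $\rho$. For $u\in\bbC^{d-1}$, define $f_u$ by
$$
f_u(0)=0,\qquad f_u'(z)=e^{2\pi i\rho}\prod_{j=1}^{d-1}(1-u_jz).
$$
Its critical points are $c_j(u)=1/u_j$. Let $\Delta_u$ be the Siegel disk and $r(u)$ its conformal radius, so that $r(tu)=r(u)/|t|$. Let $\phi_u:B(0,r(u))\to\Delta_u$ be the linearization with $\phi_u'(0)=1$. Its Taylor coefficients are polynomials in $u$.

\begin{thm}[{\cite{Zh1}}, {\cite[\S3]{Ya}}]\label{bounded}
For $u\neq0$, the boundary $\partial\Delta_u$ contains a critical point. Moreover, the rotation on $\overline\bbD$ is conjugate to $f_u$ on $\oD_u$ by a quasiconformal map of $\bbC$ whose dilatation is bounded in terms of $d$ and $\rho$.
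\end{thm}

A limit of these conjugacies maps $\bbD$ onto a rotation domain with a critical point on its boundary, hence onto the Siegel disk. So $\oD_u$ and $r(u)$ depend continuously on $u\neq0$. The set
$$
\cK:=\{u\in\bbC^{d-1}\;|\;r(u)\geq1\}
$$
is therefore closed, and it is bounded by the Koebe theorem.

\begin{prop}\label{maximum}
Theorem \ref{separation} holds for all polynomials with eventually golden rotation numbers, with the constant of Lemma \ref{zakeri}.
\end{prop}

\begin{proof}
Fix three points of $\bbD$, and for $u\in\cK$ let $a,b,b'$ be their images under $\phi_u$. Let $F(u)$ be the largest of the numbers
$$
\frac{|a-b|}{|w-b|}\quad\text{and}\quad\frac{|S(b)-S(b')|}{|S(b)+S(b')|}
$$
over all $w\neq a$ with $f_u(w)=f_u(a)$, and put $F(0)=0$. Both ratios tend to $0$ as $w\to\infty$, so $F$ is continuous on $\cK$. It is subharmonic along every holomorphic disk in $\cK$. Indeed, off a discrete set it is locally a maximum of moduli of holomorphic functions. We must show that $F\leq C$.

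Let $W\subset\bbC^{d-1}$ be an irreducible algebraic cone. Call $u^0$ a {\it peak of $W$} if, for some real linear function $L$, the restriction of $F+L$ to $W\cap\cK$ has a strict local maximum at $u^0$. Any local maximum point of $F+L+\epsilon\|u\|^2$ on $W\cap\cK$ is a peak, as one sees by replacing $\|u\|^2$ with its tangent affine function there.

\smallskip
\noindent{\it Claim.} At a peak $u^0$ of $W$, the set $E:=\{j\;|\;c_j(u^0)\in\partial\Delta_{u^0}\}$ has at least $\dim W$ elements.
\smallskip

We argue by induction on $\dim W\geq1$. No nonconstant holomorphic disk in $W\cap\cK$ passes through a peak. Hence $r(u^0)=1$, and by Theorem \ref{bounded} we can pick $j\in E$. This settles the case $\dim W=1$. Assume that $\dim W\geq2$.

Suppose first that $c_j(u)$ is not preperiodic for any $u\in W$ near $u^0$. Take a small nonconstant holomorphic disk $u(t)\in W$ through $u^0$ along which $u_j$ is constant. The orbit of $c_j$ moves holomorphically with $t$. By the $\lambda$-lemma, its closure remains a Jordan curve around $0$ on which $f_{u(t)}$ is conjugate to the rotation. This curve bounds a rotation domain and contains a critical point, so it is $\partial\Delta_{u(t)}$. By equidistribution and the mean value property,
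$$
\log r(u(t))=\lim_{N\to\infty}\frac1N\sum_{n<N}\log|f^n_{u(t)}(c_j)|.
$$
Thus $\log r(u(t))$ is harmonic, an observation that goes back to Sullivan. Write $r(u(t))=|g(t)|$ with $g$ holomorphic and $g(0)=1$. Then $g(t)u(t)$ is a nonconstant disk in $W\cap\cK$ through $u^0$, a contradiction.

So there are $u^n\to u^0$ in $W$ at which $c_j$ is preperiodic. After rescaling, $r(u^n)=1$. The preperiodic relation is a homogeneous equation in $u$ that fails at $u^0$. It therefore defines an irreducible cone $W_n\subset W$ of codimension one through $u^n$. Let $B$ be a small closed ball about $u^0$. For large $n$, the value of $F+L$ at $u^n$ exceeds its values on $W\cap\cK\cap\partial B$. Hence $W_n$ has a peak $u'$ inside $B$. By continuity, only critical points with index in $E$ can lie on $\partial\Delta_{u'}$. The point $c_j(u')$ does not, since it is preperiodic. By induction, $\#E-1\geq\dim W-1$. The claim follows.

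Apply the claim to $W=\bbC^{d-1}$. For every $\epsilon>0$, the function $F+\epsilon\|u\|^2$ attains its maximum over $\cK$ at a Zakeri polynomial of degree $d$. Now use Lemma \ref{zakeri} and let $\epsilon\to0$.
\end{proof}

\subsection{Arbitrary rotation numbers}

\begin{thm}\label{approx}
Let $f$ be a polynomial with a Siegel disk $\Delta$ centered at the fixed point $0$, with rotation number $\rho=[a_1,a_2,\ldots]$.
\begin{enumerate}[i)]
\item {\rm(\cite{BCR}, \cite{DLZ})} The number $\rho$ is Brjuno.
\item {\rm(Risler \cite{Ri})} Let $\rho_n=[a_1,\ldots,a_n,1,1,\ldots]$ and $f_n=e^{2\pi i(\rho_n-\rho)}f$. Every compact subset of $\Delta$ lies in the Siegel disk of $f_n$ for all large $n$.
\end{enumerate}
\end{thm}

Part ii) is the persistence of linearization domains under perturbations whose Brjuno series have uniformly small tails.

\begin{proof}[Proof of Theorem \ref{separation}]
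The maps $f_n$ have the same fibers as $f$. For large $n$, the Siegel disk of $f_n$ contains $a$ and a given path in $\Delta$ from $b$ to $b'$. Apply Proposition \ref{maximum} to $f_n$.
\end{proof}

\section{External Model}\label{sec:model}

Until Subsection \ref{subsec:converse}, we fix a polynomial $f$ satisfying \eqref{eq:star}. Then $f:\oD\to\oD$ is conjugate to the rotation of $\overline\bbD$. Constants may now depend on $f$, and the symbols $\lesssim$ and $\asymp$ refer to such constants.

Let $\psi:\bbH\to\bbC\setminus\oD$ be a universal covering by the upper half-plane with $\psi(z+1)=\psi(z)$. It extends continuously to $\bbR$. Let $h:\bbR\to\bbR$ be a lift of the {\it inverse} of $f|_{\partial\Delta}$, and let
$$
V:=\{v\in\bbR\;|\;\psi(h(v))\text{ is a critical point of }f\}
$$
be the set of {\it singular points}. It is nonempty, and finite modulo $1$. We translate by integers without comment.

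\begin{notn}
We write $\dH$ for the hyperbolic distance in $\bbH$, $N_R(X)$ for the closed hyperbolic $R$-neighborhood of $X$, and $\|D\phi(z)\|$ for the hyperbolic norm of a derivative. Let $H(x,r):=\{z\in\bbH\;|\;|z-x|<r\}$. For an interval $I$, let $D(I)\subset\bbH$ be the relatively closed half-disk with diameter $I$, and let $\Sigma(I):=\{z\in\bbH\;|\;\Re z\in I\}$. A {\it Stolz angle} at $x$ is a set of the form $\{|z-x|\leq C\Im z\}$.
\end{notn}

Choose $\eta<1/4$ so that $\psi(\{0<\Im z\leq\eta\})$ contains no critical value, and distinct singular points are more than $4\eta$ apart. On each component of $\bbR\setminus V$, the map $h$ is given by an inverse branch of $f$. This branch extends to a holomorphic map from the strip $\{0<\Im z<\eta\}$ into $\bbH$. The extension is continuous up to $\bbR$, and univalent on each half-disk of radius $\eta$.

A {\it base} is a real number $x$ together with a side, thought of as a point infinitesimally to the right ($x^+$) or to the left ($x^-$) of $x$. The side is usually left implicit. Each base lies in one component of $\bbR\setminus V$, and we denote the corresponding extension by $h_x$. Modulo $1$ there are finitely many maps $h_x$, so they are equicontinuous. Put
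$$
x_k:=h^k(x)\qquad\text{and}\qquad\Phi^x_k:=h_{x_{k-1}}\circ\cdots\circ h_{x_0}.
$$
The {\it orbit of $z$ along $x$} is the sequence $z_k:=\Phi^x_k(z)$, as long as it is defined. It is {\it $r$-local} if $|z_k-x_k|\leq r$ at all times under consideration.

\subsection{The two branches at a singular point}

\begin{lem}\label{two branches}
For $v\in V$ and small $t>0$, the distance $\dH(h_{v^+}(v+it),h_{v^-}(v+it))$ is bounded.
\end{lem}

\begin{proof}
Let $c=\psi(h(v))$, and let $e\geq2$ be its local degree. Put $\gamma(t):=\psi(v+it)$ and $R(t):=|\gamma(t)-f(c)|$. Call a point $w$ near $c$ a {\it bubble point} if $w\notin\oD$ and $f(w)\in\oD$. The preimage $a\in\oD$ of $f(w)$ satisfies $|a-w|\asymp|w-c|$. So \eqref{eq:sep1} gives
\begin{equation}\label{eq:bubble}
\dist(w,\oD)\gtrsim|w-c|.
\end{equation}
By continuity, \eqref{eq:sep2} holds for such $w$ and all $b,b'\in\oD$.

Two arcs of $\partial\Delta$ emanate from $f(c)$. Consider an inverse branch of $f$ on $\psi(H(v,\eta))$ that sends $f(c)$ to $c$. Since $c$ is critical, it sends at least one of the two arcs to bubble points. The branch given by $h_{v^+}$ sends the right arc into $\partial\Delta$, and the one given by $h_{v^-}$ does so for the left arc.

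\smallskip
\noindent{\it Step 1: $\dist(\gamma(t),\oD)\asymp R(t)$.} By \cite[Corollary 4.18]{Po}, there are hyperbolic geodesics from $v+it$ to $(v-2t,v-t)$ and to $(v+t,v+2t)$ whose images under $\psi$ have length $\lesssim\dist(\gamma(t),\oD)$. These images form a crosscut $\sigma_t$. Its lift by the branch $h_{v^+}$ joins $\partial\Delta$ to a bubble point. If $\sigma_t$ were much shorter than $R(t)$, this lift would contradict \eqref{eq:bubble}.

\smallskip
\noindent{\it Step 2: $R(s)\lesssim R(t)$ for $s<t$.} Suppose that $R(s)/R(t)$ is very large. Let $B$ be the disk of radius $\sqrt{R(s)R(t)}$ about $f(c)$. Let $b,b'\in\partial\Delta$ be the preimages of the endpoints of $\sigma_t$. Let $L$ be the loop formed by the segment $[b,b']$ and the arc of $\partial\Delta$ from $b'$ through $c$ to $b$. Both $\sigma_t$ and $f([b,b'])$ lie in $B$, and $\sigma_t$ separates $\gamma(s)$ from $\infty$ in $\bbC\setminus\oD$. So $f(L)$ winds once around $\gamma(s)$. Hence $L$ winds an odd number of times around some preimage $z$ of $\gamma(s)$, which is near $c$.

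By the Beurling estimate, $\partial B$ has small harmonic measure in $\bbC\setminus(\oD\cup \overline B)$ as seen from $\gamma(s)$. So $\gamma(s)$ can be joined to each of the two arcs of $\partial\Delta$ within $\psi(H(v,2s))\setminus B$. One of these two paths lifts to a path from $z$ to a bubble point $w$, and this lift misses $L$. Thus $L$ winds an odd number of times around $w$, while $|b-b'|$ is much smaller than $|b-w|$. Then $S(b')/S(b)$ is close to $-1$, contradicting \eqref{eq:sep2}.

\smallskip
\noindent{\it Step 3: $R(s)\asymp R(t)$ implies $s\asymp t$.} By Step 1 and the Koebe theorem, the points $\gamma(2^{-j})$ are centers of disjoint disks of radii $\asymp R(2^{-j})$. By Step 2, $R\asymp R(t)$ on the whole interval between $s$ and $t$. Comparing areas, we see that this interval contains boundedly many of the numbers $2^{-j}$.

\smallskip
\noindent{\it Step 4.} Let $\gamma_\pm(t):=\psi(h_{v^\pm}(v+it))$. By Step 1, every point $w$ of these two curves satisfies \eqref{eq:bubble}. Near $c$, the curves divide the plane into two sectors, one of which, say $G$, misses $\oD\setminus\{c\}$. A segment from a point of $G$ to $\oD$ must meet $\partial G$. So \eqref{eq:bubble} holds on $G$ near $c$, with a smaller constant. The circle about $c$ through $\gamma_+(t)$ contains an arc that crosses $G$ from some $\gamma_+(t')$ to some $\gamma_-(t'')$. This arc has bounded hyperbolic length in $\bbC\setminus\oD$. By Step 3, $t'\asymp t''\asymp t$. The lemma follows.
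\end{proof}

\subsection{Geometry of a single pullback}

\begin{prop}\label{one step}
There are $C,c>0$ such that the following holds for $z=a+iy$ with $y$ small.
\begin{enumerate}[i)]
\item We have $|h([a-y,a])|\asymp|h([a,a+y])|$. For every base $x\in[a-2y,a+2y]$, the point $h_x(z)$ is within hyperbolic distance $C$ of $h(a)+i|h([a,a+y])|$.
\item If $z$ is near $v\in V$ and $a\leq v$, then $h_{v^+}(z)$ is within hyperbolic distance $C$ of $h_{v^+}(v+it)$ for some small $t>0$.
\item For every base $x$ we have $\log\|Dh_x(z)\|\leq Cy^2$. If $z$ is near $v\in V$, then
$$
\log\|Dh_{v^+}(z)\|\leq Cy^2-c\frac{y^2}{|z-v|^2},
$$
and if moreover $a\leq v$, then $\log\|Dh_{v^+}(z)\|\leq Cy^2-c$.
\end{enumerate}
The symmetric statements hold for $v^-$.
\end{prop}

\begin{proof}
i) Bases in $[a-2y,a+2y]$ give at most two maps $h_x$. By Lemma \ref{two branches} and the Schwarz lemma, their values at $z$ are a bounded distance apart. Divide $[a-2y,a+2y]$ into four equal intervals. Each contains an interval of length $y/2$ on which one of these maps equals $h$. So the four images under $h$ all have definite harmonic measure as seen from $h_x(z)$. Both assertions follow.

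ii) By i), the curves $h_{v^\pm}(v+it)$ lie in a Stolz angle at $h(v)$ and pass through all small heights. Near $h(v)$, the complement of this angle is covered by the image of the right quadrant at $v$ under $h_{v^+}$ and the image of the left quadrant under $h_{v^-}$. Distinct inverse branches have disjoint images. So $h_{v^+}$ maps the left quadrant near $v$ into the Stolz angle.

iii) The hyperbolic densities of $H(a,\eta/2)$ and $\bbH$ at $z$ have ratio $1+O(y^2)$. This gives the first bound. By ii), $h_{v^+}$ maps a real interval to the left of $v$ onto a curve $\beta$ in the Stolz angle. The image of $H(v,\eta)$ omits $\beta$. Removing a point at distance $s$ from $h_{v^+}(z)$ multiplies the hyperbolic density there by at least $1+c'e^{-2s}$. Finally, the distance from $h_{v^+}(z)$ to $\beta$ is bounded if $a\leq v$. In general it is at most $\log(|z-v|/y)+O(1)$, by comparison with the point $v+i|z-v|$.
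\end{proof}

\begin{rem}
In ii), we claim no relation between $t$ and $|z-v|$, except that $t\to0$ as $z\to v$. The ratio $t/|z-v|$ may be huge. This is the blow-up described in \cite{DLi}.
\end{rem}

\section{A Priori Bounds on the Circle}\label{sec:real}

The {\it combinatorial length} of an interval is its mass for the invariant probability measure of $h$ on $\bbR/\bbZ$. Let $p_n/q_n$ be the convergents of $\rho$, and put $\ell_n:=|q_n\rho-p_n|$. Then
$$
q_{n+2}=a_{n+2}q_{n+1}+q_n\qquad\text{and}\qquad\ell_n=a_{n+2}\ell_{n+1}+\ell_{n+2}.
$$
The map $h^{q_n}$ moves every point by combinatorial distance $\ell_n$, in a direction that alternates with $n$. Any $q_{n+1}$ consecutive points of an orbit cut the circle into arcs of combinatorial length between $\ell_n$ and $2\ell_n$.

\begin{notn}
Let $I_n(x)$ be the closed interval of combinatorial radius $\ell_n$ about $x$. Put
$$
y_n(x):=|I_n(x)|\qquad\text{and}\qquad\zeta_n(x):=x+iy_n(x).
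$$
Note that $y_n\to0$ uniformly. Throughout, the level $n$ is taken to be large.
\end{notn}

\subsection{Real bounds}

The next two lemmas follow the argument of \'Swi\c atek and Herman \cite{Sw}, \cite{He}. Compare the quasicritical circle maps of Avila and Lyubich \cite{AL}.

\begin{lem}[Bounded distortion]\label{koebe}
Fix $N$. Let $I$ be an interval of combinatorial length at most $N\ell_n$, and let $k\leq Nq_{n+1}$. The following holds with constants depending on $N$.
\begin{enumerate}[i)]
\item If the interior of $h^j(I)$ misses $V$ for all $j<k$, then $h^k$ extends univalently to the open disk with diameter $I$, and maps $D(I)$ into $N_C(D(h^k(I)))$.
\item Let $M\subset I$, and suppose both components of $I\setminus M$ have length at least $\epsilon|M|$. Then their images under $h^k$ have length at least $\epsilon'|h^k(M)|$, where $\epsilon'=\epsilon'(\epsilon,N)>0$.
\end{enumerate}
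\end{lem}

\begin{proof}
The intervals $h^j(I)$ with $j\leq k$ have bounded intersection multiplicity. So $\sum|h^j(I)|$ is bounded, and only boundedly many of them meet $V$.

In i), each step extends by reflection to a disk of radius $\eta$, slit along $\bbR\setminus h^j(I)$. By the almost Schwarz inclusion (see \cite{dFdM} or \cite[\S2.2]{Ya}), it maps a Poincar\'e neighborhood of $h^j(I)$ into one of $h^{j+1}(I)$, with a loss of angle $o(|h^j(I)|)$. The total loss is small.

For ii), use Proposition \ref{one step} i) at the steps that meet $V$. Between them, use i) and the Koebe theorem.
\end{proof}

\begin{lem}[Bounded real geometry]\label{real}
Adjacent intervals of combinatorial length $\ell_n$ have comparable lengths.
\end{lem}

\begin{proof}
Call such intervals arcs, and let $M_0$ be a shortest arc. Put $M_j=h^{jq_n}(M_0)$. Apply Lemma \ref{koebe} ii) to $M_0$ and its two neighbors. This gives $|M_2|\lesssim|M_1|\lesssim|M_0|$. Any arc $M$ equals $h^k(M')$ for some $k<q_{n+1}$ and some arc $M'\subset M_0\cup M_1\cup M_2$. Since $|M'|\lesssim|M_0|$, both neighbors of $M'$ have length $\gtrsim|M'|$. By the same lemma, both neighbors of $M$ have length $\gtrsim|M|$.
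\end{proof}

We record three consequences. First, $y_n(x')\asymp y_n(x)$ when $x'$ is within combinatorial distance $O(\ell_n)$ of $x$. Second, $h^k|_I$ is uniformly quasisymmetric in the setting of Lemma \ref{koebe}. Third, since $\ell_n>2\ell_{n+2}$, there is $\mu<1$ with
\begin{equation}\label{eq:decay}
y_{n+2}(x)\leq\mu\,y_n(x).
\end{equation}

\subsection{Control of the hyperbolic derivative}

The maps $h_x$ are defined only on a strip, so they may expand the hyperbolic metric slightly. The next lemma shows that this does not accumulate. It is analogous to the negativity of the Schwarzian derivative of deep return maps \cite{Ko}.

Let $z_j=a+iy$ be a point of an orbit along $x$. We say that step $j$ is {\it $\delta$-tame} if the interval spanned by $x_j$ and $[a-y/\delta,a+y/\delta]$ misses $V$. Suppose the orbit is $r$-local, where $r$ is small in terms of $\delta$. Then Proposition \ref{one step} iii) shows that
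\begin{equation}\label{eq:gain}
\log\|Dh_{x_j}(z_j)\|\leq-c\delta^2/4\qquad\text{if step $j$ is not $\delta$-tame.}
\end{equation}

\begin{lem}\label{nonexpansion}
For each $\epsilon>0$ there is $r>0$ such that $\|D\Phi^x_k(z)\|\leq1+\epsilon$ whenever the orbit of $z$ is $r$-local up to time $k$.
\end{lem}

\begin{proof}
We choose a level $m$, then $\delta$, and then $r$. Divide time into blocks of length $q_{m+1}$. The total of the terms $Cy^2$ over a block, complete or not, is at most $Cq_{m+1}r^2$. So it suffices to show that a complete block does not expand. This follows from \eqref{eq:gain} if one of its steps is not $\delta$-tame.

Consider a tame block starting at $z=a+iy$. If $\delta$ is small in terms of $m$, the Koebe theorem gives
$$
z_j-h^j(a)=iy\,(h^j)'(a)\,(1+O(q_{m+1}\delta))
$$
throughout the block. Let $A=(a-s,a+s)\cap I_m(a)$, with $s\leq y_m(a)$ maximal such that the interior of $h^j(A)$ misses $V$ during the block. By quasisymmetry and the Koebe theorem, $|h^j(A)|\asymp s\,(h^j)'(a)$. Hence $\Im z_j\asymp(y/s)|h^j(A)|$, with constants independent of $m$. So the terms $Cy^2$ add up to at most
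$$
C'(y/s)^2\sum_j|h^j(A)|^2\lesssim(y/s)^2\max y_m.
$$
On the other hand, the closure of some $h^j(A)$ in the block meets $V$. At that step, Proposition \ref{one step} iii) gives a gain $\gtrsim(y/s)^2$. For large $m$, the gain exceeds the loss.
\end{proof}

Apply the lemma along a geodesic and induct on time. This gives the following statement, which we use constantly.

\begin{cor}[Lipschitz principle]\label{lipschitz}
For each $R$ there is $r>0$ with the following property. If the orbit of $z$ along $x$ is $r$-local up to time $k$ and $\dH(z,z')\leq R$, then the orbit of $z'$ along $x$ is defined up to time $k$, and $\dH(z_j,z'_j)\leq2\dH(z,z')$ for $j\leq k$.
\end{cor}

\subsection{Following the real dynamics}

\begin{lem}\label{shadow}
Fix $N$. Let $0<y\leq y_n(x)$ and $k\leq Nq_{n+1}$, and put $A=[x-y,x+y]\cap I_n(x)$. Then $\Phi^x_k(x+iy)$ is within bounded hyperbolic distance of $x_k+i|h^k(A)|$. In particular, $\Phi^x_k(\zeta_n(x))$ is within bounded hyperbolic distance of $\zeta_n(x_k)$.
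\end{lem}

\begin{proof}
By quasisymmetry, $x_j$ divides $h^j(A)$ into comparable parts. There are boundedly many steps at which $h^j(A)$ meets $V$. At these steps use Proposition \ref{one step} i). Between them use Lemma \ref{koebe} i) and the Koebe theorem. The Lipschitz principle carries the boundedly many errors forward.
\end{proof}

\begin{lem}[Comparable levels]\label{levels}
If $x=h^j(v)$ with $v\in V$ and $|j|\leq q_{n+1}$, then $y_{n+1}(x)\asymp y_n(x)$.
\end{lem}

\begin{proof}
By the quasisymmetry of $h^{|j|}$, it is enough to treat $x=v$. By Lemmas \ref{shadow} and \ref{real}, the map $\Phi^v_{q_{n+1}}$ moves both $\zeta_n(v)$ and $\zeta_{n+1}(v)$ by a hyperbolic distance at most $C$. Its first step contracts the vertical segment between these points by a definite factor. By Lemma \ref{nonexpansion}, the whole map contracts the segment by a factor $\kappa<1$. So the length $L$ of the segment satisfies $L\leq\kappa L+2C$.
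\end{proof}

\section{Hyperbolic Geometry Near the Circle}\label{sec:hyp}

In this section and the next, distances between points of $\bbH$ are hyperbolic unless they are written with absolute values.

\subsection{Definite contraction}

If $a_{m+2}$ is large, an orbit can remain tame for a long time near an almost parabolic point of $h^{q_{m+1}}$. The next lemma shows that it cannot do so for much longer than $q_{m+2}$ steps, because the base moves away.

\begin{lem}\label{tame}
There are $\delta,r,C>0$ with the following property. If the orbit of $z$ along $x$ is $r$-local and $\delta$-tame for $20q_{n+1}$ steps, then $|z-x|\leq Cy_n(x)$.
\end{lem}

\begin{proof}
Suppose that the orbit of $z$ along some base $a$ stays in a Stolz angle of fixed aperture at $h^j(a)$. If $\delta$ is small, tameness implies by induction that $V$ never separates $h^j(a)$ from $x_j$. So the orbits along $a$ and along $x$ coincide. Let $Z_i:=\{\zeta_i(a)\;|\;a\in\bbR\}$. We obtain two facts about orbits that are tame for $q_{i+1}$ steps.
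\begin{enumerate}[(1)]
\item If $\Im z\leq y_i(\Re z)$, then $\Re z$ is within combinatorial distance $2\ell_i$ of $x$. Indeed, Lemma \ref{shadow} lets us take $a=\Re z$, and any longer interval covers a singular point within $q_{i+1}$ steps.
\item Given $R$, if $\delta$ and $r$ are small enough, then $\dH(z,Z_i)>R$. Otherwise $z$ is within $R$ of some $\zeta_i(a)$, and its orbit along $a$ stays within $2R+O(1)$ of $\zeta_i(h^j(a))$. At some time $j<q_{i+1}$, the interval $I_i(h^j(a))$ meets $V$. That step is not tame.
\end{enumerate}

Write $z=a+iy$, and define $m$ by $y_{m+1}(a)<y\leq y_m(a)$. If $m\geq n$, the lemma follows from (1). Suppose that $m<n$. Let $w_j$ be the point of the orbit at time $jq_{m+1}$, for $0\leq j\leq7(a_{m+2}+1)$. These times are at most $14q_{m+2}$, so at least $q_{m+2}$ tame steps remain after each of them. By (2), every $w_j$ is farther than $R$ from $Z_m\cup Z_{m+1}$.

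We claim that if $w_j$ lies between $Z_{m+1}$ and $Z_m$, then $\dH(w_j,w_{j+1})\leq C_0$, with $C_0$ independent of $R$. Let $A$ be the interval that Lemma \ref{shadow} associates to $w_j$ at level $m$, so that $|A|\asymp\Im w_j$. The map $h^{q_{m+1}}$ moves $\Re w_j$ by at most $e^{-R}\Im w_j$. By Lemma \ref{real}, it moves each endpoint of $A$ by $O(|A|)$. One endpoint moves outward. So $|h^{q_{m+1}}(A)|\asymp|A|$, and the claim follows from Lemma \ref{shadow}.

By Lemma \ref{levels}, the two curves are within some distance $C_1$ of each other over the points $h^i(v)$, $0\leq i<q_{m+1}$. Take $R>C_0+C_1$. Then the geodesic from $w_j$ to $w_{j+1}$ meets neither curve, and does not pass over any of these points. By induction, all $w_j$ lie between the curves, and all $\Re w_j$ lie in one interval of combinatorial length $2\ell_m$. By (1), the corresponding bases lie in an interval of combinatorial length $6\ell_m$. But they travel $7(a_{m+2}+1)\ell_{m+1}>7\ell_m$. This is a contradiction.
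\end{proof}

\begin{prop}[Definite contraction]\label{contraction}
There are $\kappa<1$, $r>0$ and an integer $\nu$ with the following property. Let $L\geq1$ be an integer. Suppose that $|z-x|\geq e^{-L}y_n(x)$, and that the orbit of $z$ along $x$ is $r$-local up to a time $k\geq q_{n+\nu L}$. Then $\|D\Phi^x_k(z)\|\leq\kappa$.
\end{prop}

\begin{proof}
By \eqref{eq:decay} and Lemma \ref{tame}, some step before time $k$ is not $\delta$-tame. Apply \eqref{eq:gain} to this step. Apply Lemma \ref{nonexpansion}, with a small $\epsilon$, to the steps before and after it.
\end{proof}

It is essential that $\kappa$ does not depend on $L$. Only the waiting time does.

\subsection{Pullbacks of vertical segments}

For quadratic polynomials, the next statement is closely related to the angular control of bubbles in \cite{DLi}, which is proved there in the near-degenerate regime.

\begin{prop}[Vertical segments stay nontangential]\label{vertical}
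There are $n_0$ and $C$ such that the following holds. Let $v\in V$, taken with either side. Let $n\geq n_0$ and $y_{n+1}(v)\leq t\leq y_n(v)$. Then the orbit of $v+it$ along $v$ is defined for all times $k$, and
$$
\dH\big(\Phi^v_k(v+it),\,\zeta_m(h^k(v))\big)\leq C,
$$
where $m\geq n$ is the smallest integer with $k\leq q_{m+1}$.
\end{prop}

\begin{proof}
Let $\sigma_n$ be the vertical segment from $\zeta_{n+1}(v)$ to $\zeta_n(v)$. By Lemma \ref{levels}, its length is bounded. Fix $r$ small enough for Proposition \ref{contraction}, and for Lemma \ref{nonexpansion} with $\epsilon=1$. Let $k_*\leq\infty$ be the largest time up to which the orbits of all $\sigma_n$ with $n\geq n_0$ are $r$-local. For $j\geq0$, put
$$
\lambda_j:=\sup\{\|D\Phi^v_k(z)\|\;|\;n\geq n_0,\ z\in\sigma_n,\ q_{n+j}\leq k\leq k_*\},
$$
with $\sup\varnothing=0$. These numbers are nonincreasing and at most $2$. Let $L_j:=1+\lambda_0+\cdots+\lambda_j$.

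Let $z\in\sigma_n$, and let $k\leq k_*$ satisfy $q_{n+j}\leq k\leq q_{n+j+1}$. The segment from $z$ to $\zeta_{n+j}(v)$ lies in $\sigma_n\cup\cdots\cup\sigma_{n+j}$. So its image under $\Phi^v_k$ has length $\lesssim L_j$. By Lemma \ref{shadow},
\begin{equation}\label{eq:distance}
\dH\big(\Phi^v_k(z),\zeta_{n+j}(h^k(v))\big)\leq C_0L_j.
\end{equation}
In particular, $\Im\Phi^v_k(z)\geq e^{-C_0L_j}y_{n+j}(h^k(v))$. Apply Proposition \ref{contraction} from time $k=q_{n+j}$ onward. We obtain
$$
\lambda_{j'}\leq\kappa\lambda_j\qquad\text{for }j'=j+\lceil C_1L_j\rceil.
$$
Define $j_0=0$ and $j_{i+1}=j_i+\lceil C_1L_{j_i}\rceil$. Then $\lambda_{j_i}\leq2\kappa^i$, and hence
$$
L_{j_{i+1}}\leq L_{j_i}\big(1+2(C_1+1)\kappa^i\big).
$$
Thus $L_j$ is bounded independently of $j$, $n_0$ and $k_*$.

The required estimate for $k\leq k_*$ now follows from \eqref{eq:distance}, or from Lemma \ref{shadow} if $k<q_n$. It shows that up to time $k_*$ the orbits are in fact $O(\max y_{n_0})$-local. If $n_0$ is large, equicontinuity implies that they are still $r$-local one step later. Hence $k_*=\infty$.
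\end{proof}

Put $t_0:=\min_{v\in V}y_{n_0}(v)$. The proposition shows that the curve $\Phi^v_k(v+i(0,t_0])$ lies in a fixed Stolz angle at $h^k(v)$. It also shows that the orbit of $v+it$ is $\omega(t)$-local. Here and below, $\omega(t)$ and $\epsilon_n$ stand for quantities that tend to $0$ as $t\to0$ and $n\to\infty$ respectively, uniformly in all other data.

\begin{cor}\label{descent}
There is $t_1\in(0,t_0]$ with the following property. Let $x$ be a base within combinatorial distance $2\ell_n$ of $v\in V$. Let $k\in\{q_{n+1},2q_{n+1}\}$ and $y_n(v)\leq t\leq t_1$. Then the orbit of $v+it$ along $x$ is $\omega(t)$-local up to time $k$, and $\Phi^x_k(v+it)$ is within bounded distance of $\zeta_n(v)$.
\end{cor}

\begin{proof}
Let $w_j:=\Phi^v_j(v+it)$. For $q_n<j\leq k$, Proposition \ref{vertical} places $w_j$ within bounded distance of $\Phi^v_j(\zeta_n(v))$. By Lemma \ref{shadow}, it is then within bounded distance of $\zeta_n(h^j(v))$. In particular, $w_k$ is within bounded distance of $\zeta_n(v)$. Together with Proposition \ref{vertical} for $j\leq q_n$, this also shows that every $w_j$ lies in a fixed Stolz angle at $h^j(v)$, at height $\gtrsim y_n(h^j(v))$.

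The maps used along $x$ and along $v$ differ only when $h^j([v,x])$ meets $V$, which happens boundedly many times. At such a step, their values at $w_j$ are a bounded distance apart by Proposition \ref{one step} i). The Lipschitz principle finishes the proof.
\end{proof}

\section{Shrinking of Pullbacks Along the Circle}\label{sec:shrink}

We can now prove the main technical result.

\begin{thm}[Uniform shrinking]\label{shrinking}
There are $r>0$ and a sequence $\delta_k\to0$ such that for every base $x$ and every $k$, the map $\Phi^x_k$ is defined on $H(x,r)$, and
$$
\Phi^x_k(H(x,r))\subset H(x_k,\delta_k).
$$
\end{thm}

\subsection{Pulling back through boundedly many cuts}

\begin{lem}\label{cuts}
Fix $N$. Let $I$ be an interval of combinatorial length at most $N\ell_n$, let $x\in I$ be a base, and let $k\leq Nq_{n+1}$. Let $J\subset I$ be the largest interval containing $x$ such that the interior of $h^j(J)$ misses $V$ for all $j<k$. Then the orbits of the points of $D(I)$ along $x$ are $\epsilon_n$-local up to time $k$, and
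$$
\Phi^x_k(D(I))\subset N_C(\Sigma(h^k(J))),\qquad C=C(N).
$$
\end{lem}

\begin{proof}
Let $J_j$ be defined like $J$, with $j$ in place of $k$, and put $M_j:=h^j(J_j)$. Call $j$ a {\it cut} if the interior of $M_j$ meets $V$. There are boundedly many cuts.

Suppose that an endpoint $e$ of $M_j$ was created by a cut at time $l<j$, so that $e=h^{j-l}(v)$ for some $v\in V$. We attach to it the curve $\Phi^v_{j-l}(v+i(0,t_0])$, where $v$ is taken with the side facing the base. This curve lies in a fixed Stolz angle at $e$. Let $Q_j$ be the union of $D(M_j)$ and the curves attached to the endpoints of $M_j$. Then $Q_0=D(I)$, and $Q_k$ lies within bounded distance of $\Sigma(M_k)$.

Suppose there is no cut from time $j$ until time $j'$. Then the same maps are used along the base and along both endpoints. So curves are mapped to curves. By Lemma \ref{koebe} i), $D(M_j)$ is mapped within bounded distance of $D(M_{j'})$.

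Now let $j$ be a cut, with $M_j=[e,e']$ and $v\in(e,e')$. Assume that the base lies to the right of $v$. The curve at $e'$ is mapped to the curve at $h(e')$. The rest of $Q_j$ is within bounded distance of
$$
D([v,e'])\cup\{\Re z\leq v\}.
$$
The first of these sets is mapped within bounded distance of $D(M_{j+1})$. By Proposition \ref{one step} ii), the points of the second set that are near $v$ are mapped within bounded distance of the new curve at $h(v)$.

At each of these boundedly many stages, points of $Q_j$ that are close to the base stay close to it. At a cut this is equicontinuity, and between cuts it follows from Lemma \ref{koebe} and Proposition \ref{vertical}. So only points within $\epsilon_n$ of the base occur. The Lipschitz principle therefore applies, and $\Phi^x_k(Q_0)\subset N_C(Q_k)$.
\end{proof}

\subsection{Passing to the next level}

Normalize so that $0\in V$. We write $\langle\alpha,\beta\rangle$ for the interval whose endpoints are at signed combinatorial distances $\alpha$ and $\beta$ from $0$. Put
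$$
D_n:=D(\langle-10\ell_n,10\ell_n\rangle),\qquad\Lambda:=i(0,t_1],\qquad A_n:=D_n\cup\Lambda.
$$
A base is {\it in position $n$} if its combinatorial distance from $0$ is between $\ell_n$ and $2\ell_n$, and $h^{q_{n+1}}$ moves it toward $0$.

\begin{lem}\label{next level}
There is $C$ with the following property. If $x$ is in position $n$, then there is a time $k$ with $q_{n+1}\leq k\leq6q_{n+2}$ such that $x_k$ is in position $n+1$ and
$$
\Phi^x_k(A_n)\subset N_C(A_{n+1}).
$$
The orbit of $z\in A_n$ is $(\epsilon_n+\omega(|z|))$-local up to time $k$, and $|z_k-x_k|\leq\epsilon_n$.
\end{lem}

\begin{proof}
Write $q=q_{n+1}$, and assume that $h^q$ moves points to the right. We apply $h^q$ until the base enters $\langle-\ell_{n+1},0\rangle$, and then twice more. This defines $k$. The number of applications may be arbitrarily large, so the errors must not be allowed to add up.

The points $h^{-j}(V)$ with $0\leq j<q$ cut the circle into arcs, which we call {\it gates}. Each gate has combinatorial length at most $2\ell_n$, and boundedly many gates meet $\langle-2\ell_n,0\rangle$. Let $G$ be one of these, so that $G\subset\langle-4\ell_n,0\rangle$. All bases in $G$ define the same map $T$ of length $q$. By Lemma \ref{cuts}, $T(D_n)$ is within bounded distance of $\Sigma(h^q(G))$. By Lemma \ref{real}, $h^q(G)$ lies well inside $\langle-10\ell_n,10\ell_n\rangle$. Using also Corollary \ref{descent}, we get
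\begin{equation}\label{eq:gate}
T(D_n)\subset D_n\cup N_{C}(\Lambda\setminus D_n)\qquad\text{and}\qquad T(\Lambda\setminus D_n)\subset N_{C}(\zeta_n(0)).
\end{equation}

Suppose that the base stays in $G$ for $l$ applications of $T$. Let $s$ be the left endpoint of $G$. The base $s^+$ lies behind ours, so it also stays in $G$ for $l$ applications. By Lemma \ref{levels}, $\zeta_{n+1}(s)$ is within bounded distance of $\zeta_n(0)$. Now apply Lemma \ref{shadow} at level $n+1$. For all $j\leq l$, the point $T^j(\zeta_{n+1}(s))$ is within bounded distance of $\zeta_{n+1}(h^{jq}(s))$, and hence of $D_n$.

Let $z\in A_n$. Either its iterates under $T$ all lie in $D_n$, or there is a first one that does not. By \eqref{eq:gate}, that iterate is within bounded distance of $\Lambda\setminus D_n$, and the next one is within bounded distance of $\zeta_{n+1}(s)$. By the Lipschitz principle, all later iterates follow the orbit of $\zeta_{n+1}(s)$. Therefore
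$$
T^j(A_n)\subset N_{C'}(A_n)\qquad\text{for all }j\leq l,
$$
with $C'$ independent of $l$. The base visits boundedly many gates. So when it enters $\langle-\ell_{n+1},0\rangle$, the image of $A_n$ is still within bounded distance of $A_n$.

Apply Lemma \ref{cuts} to the last $2q$ steps. The point $0$ is singular, and the left endpoint of $\langle-\ell_{n+1},0\rangle$ is mapped to $0$ after $q$ steps. So $J\subset\langle-\ell_{n+1},0\rangle$, and $h^{2q}(J)\subset\langle\ell_{n+1},2\ell_{n+1}\rangle$. Hence the base arrives in position $n+1$, and $D_n$ is mapped within bounded distance of $A_{n+1}$. By Corollary \ref{descent}, $\Lambda\setminus D_n$ is mapped within bounded distance of $\zeta_n(0)\in A_{n+1}$. This proves the inclusion.

The statements on locality follow from those in Lemma \ref{cuts} and Corollary \ref{descent}. Note that after the first $q$ steps, every point of $A_n$ is within $\epsilon_n$ of the base.
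\end{proof}

\subsection{Proof of uniform shrinking}

\begin{proof}[Proof of Theorem \ref{shrinking}]
Let $x$ be in position $n$. By Lemma \ref{real}, every $w\in\bbH\setminus D_n$ satisfies $|w-x|\gtrsim y_n(x)$. So by Proposition \ref{contraction}, there is an integer $\tau$, independent of $n$, such that
\begin{equation}\label{eq:outside}
\|D\Phi^x_k(w)\|\leq\kappa\qquad\text{for }w\notin D_n\text{ and }k\geq q_{n+\tau},
\end{equation}
provided the orbit of $w$ is sufficiently local.

Apply Lemma \ref{next level} $\tau$ times. We get a time $k\geq q_{n+\tau}$ at which the base is in position $n+\tau$. By the Lipschitz principle, the points of $A_n$ near $0$ are mapped into $N_{C_\tau}(A_{n+\tau})$, where $C_\tau$ is independent of $n$. Put $R:=C_\tau/(1-\kappa)$.

Let $z\in N_R(A_n)$, with $n$ large and $|z|$ small in terms of $R$. Let $z'$ be a nearest point of $A_n$. The geodesic from $z'$ to $z$ has length at most $R$, and it misses $D_n$ except possibly at $z'$. Its orbit follows that of $z'$, so \eqref{eq:outside} applies. We conclude that
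$$
\dH(z_k,A_{n+\tau})\leq\kappa R+C_\tau=R.
$$
Moreover, the orbit of $z$ is $(\epsilon_n+\omega(|z|))$-local up to time $k$, and $|z_k-x_k|\leq\epsilon_n$. Thus $z_k$ satisfies the same hypotheses at level $n+\tau$, and the argument can be repeated indefinitely. The duration of each round is bounded in terms of its level. Hence $|z_k-x_k|\to0$ uniformly in $z$ and $x$.

Finally, fix one large $n$. Since $h$ is minimal, every base reaches position $n$ within a bounded time. By equicontinuity, if $r$ is small, then $H(x,r)$ is carried into $D_n$ at that time.
\end{proof}

\section{Local Connectivity on the Siegel Boundary}\label{sec:lc}

In this section $J_f$ is connected. Let $\cR_t(s)$ be the point of $\cR_t$ at potential $d^{-s}$, so that $f(\cR_t(s))=\cR_{dt}(s-1)$.

\subsection{Uniform landing of rays}

The following proof adapts the classical argument of Douady, Eremenko and Levin for repelling periodic points; see also \cite{Pr}.

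\begin{prop}\label{landing}
There are $s_0$ and a function $\theta(s)$, tending to $0$ as $s\to\infty$, such that the compact set
$$
\Theta:=\{(t,x)\in\bbR/\bbZ\times\partial\Delta\;|\;|\cR_t(s)-x|\leq\theta(s)\text{ for all }s\geq s_0\}
$$
projects onto $\partial\Delta$.
\end{prop}

\begin{proof}
We lift arcs of rays to $\bbH$ by $\psi$. Let $r$ and $\delta_k$ be given by Theorem \ref{shrinking}, and fix $k$ with $\delta_k<r/2$. The arcs $\cR_t([s-k,s])$ have bounded hyperbolic length in $A^\infty_f$. So their diameters tend to $0$ uniformly as $s\to\infty$. For large $s$, their lifts near $\bbR$ have Euclidean diameter less than $r/2$.

Since $\partial\Delta\subset\partial A^\infty_f$, we can choose such a large $s_0$, a base $x$, and a ray $\cR^0$ with $\cR^0(s_0)\in H(x,r/2)$. Suppose we have a ray $\cR^j$ with
$$
\cR^j([s_0,s_0+jk])\subset H(x_{jk},r/2).
$$
Then $\cR^j([s_0-k,s_0+jk])\subset H(x_{jk},r)$. Pull this arc back $k$ times along $x_{jk}$. We get an arc $\cR^{j+1}([s_0,s_0+(j+1)k])$ of a new ray, and it lies in $H(x_{(j+1)k},r/2)$. This defines the rays $\cR^j$ inductively. By construction,
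$$
\cR^j([s_0+(i-1)k,s_0+ik])\subset H(x_{jk},\delta_{ik})\qquad\text{for }1\leq i\leq j.
$$
The points $x_{jk}$ are dense modulo $1$. Passing to limits along subsequences and projecting by $\psi$ gives the proposition.
\end{proof}

\subsection{Small neighborhoods}

Call $x\in\partial\Delta$ {\it regular} if none of the points $f^k(x)$ with $k\geq0$ is critical. Every point of $\partial\Delta$ has a regular iterate.

\begin{lem}\label{one ray}
Exactly one ray lands at each regular point.
\end{lem}

\begin{proof}
Suppose that two rays land at $x$. Their images under $f^k$ are two distinct rays landing at $f^k(x)$. Let $\alpha_k>0$ be the angular size of the sector between them that misses $\Delta$. These sectors are pairwise disjoint, so $\alpha_k\to0$. Near $f^k(x)$, the map $f$ is an orientation-preserving homeomorphism that sends $\Delta$ into $\Delta$. So $\alpha_{k+1}\equiv d\alpha_k$ modulo $1$. This is impossible.
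\end{proof}

\begin{prop}\label{neighborhoods}
Every regular point $x$ has arbitrarily small Jordan neighborhoods $P$ such that $\partial P\cap K_f$ is an arc in $\oD$ and $P\cap J_f$ is connected. Moreover, the only impression containing $x$ is $\{x\}$.
\end{prop}

\begin{proof}
Let $\cR_t$ land at $x$, and fix a large $s$. Take $(t_a,a),(t_b,b)\in\Theta$ with $a$ and $b$ on opposite sides of $x$. By Lemma \ref{one ray} and the compactness of $\Theta$, the angles $t_a$ and $t_b$ tend to $t$ as $a,b\to x$. Form a Jordan curve from the tails $\cR_{t_a}([s,\infty))$ and $\cR_{t_b}([s,\infty))$, the short equipotential arc between their starting points, and a small closed crosscut of $\Delta$ from $a$ to $b$. Let $P$ be its inside. If $s$ is large and $a,b$ are then taken close to $x$, the domain $P$ is as small as we like.

The domain $P$ contains the smaller of the two parts into which the crosscut divides $\Delta$. Hence it contains the open arc $(a,b)\ni x$ of $\partial\Delta$. Every angle whose impression contains $x$ therefore lies in $[t_a,t_b]$, and so equals $t$. As $t$ is interior to this arc of angles, $\Imp(t)\subset\overline P$. Thus $\Imp(t)=\{x\}$.

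Only countably many points $a\in\partial\Delta$ are cut points of $J_f$. Indeed, for each of them choose a nonempty clopen subset of $J_f\setminus\{a\}$ that misses $\partial\Delta$. Since $J_f$ is connected, these open subsets of $J_f$ are pairwise disjoint. So we may assume that neither $a$ nor $b$ is a cut point.

Let $B$ be a clopen subset of $P\cap J_f$ that misses the arc $(a,b)$. The tail of $\cR_t$, continued through $x$ by an arc in $\Delta$, divides $P$ into two parts and misses $B$. The portion of $B$ on the side of $a$ is clopen in $J_f\setminus\{a\}$, so it is empty. The same holds on the side of $b$. Hence $P\cap J_f$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem A, sufficiency of \eqref{eq:star}]
Let $x\in\partial\Delta$, and choose $k$ so that $x':=f^k(x)$ is regular. An impression containing $x$ is a continuum that $f^k$ maps to $\{x'\}$. So it is trivial. Statement ii) follows from Proposition \ref{landing} and Lemma \ref{one ray}.

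Let $P$ be a small neighborhood of $x'$ given by Proposition \ref{neighborhoods}. Let $P'$ be the component of $f^{-k}(P)$ containing $x$. Then $P'$ is small, the map $f^k:P'\to P$ is proper, and $x$ is the only preimage of $x'$ in $P'$. A nonempty clopen subset of $P'\cap J_f$ is mapped onto $P\cap J_f$, so it contains $x$. Hence $P'\cap J_f$ is connected. This proves i).

The set $\partial P'\cap K_f$ consists of finitely many arcs, each contained in $\oD$ or disjoint from it. So only finitely many components of $K_f\setminus\oD$ meet $\partial P'$. Cover $\partial\Delta$ by finitely many such domains $P'$ of diameter less than $\epsilon$. Since $K_f$ is a continuum, every component of $K_f\setminus\oD$ accumulates on $\partial\Delta$. Thus all but finitely many components lie inside one of these domains. This proves iii).
\end{proof}

\subsection{The converse}\label{subsec:converse}

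We no longer assume \eqref{eq:star}. What follows is the argument of Douady and Sullivan, localized at $\partial\Delta$.

\begin{lem}\label{jordan}
If every point of $\partial\Delta$ has arbitrarily small connected neighborhoods in $J_f$, open or not, then $\partial\Delta$ is a Jordan curve.
\end{lem}

\begin{proof}
Every prime end of $\Delta$ is represented by crosscuts that converge to a point of $\partial\Delta$. Their endpoints are joined by small continua in $J_f$. So the parts of $\Delta$ that they cut off shrink to a point. Hence the linearization extends continuously to $\overline\bbD$, and $\partial\Delta$ is a Jordan curve by \cite[Lemma 18.7]{Mi}.
\end{proof}

\begin{proof}[Proof of Theorem A, necessity of \eqref{eq:star}]
Assume that all impressions meeting $\partial\Delta$ are trivial, and let $x\in\partial\Delta$. Cover the compact set $\{t\;|\;x\in\Imp(t)\}$ by finitely many short open arcs that meet it. The impressions of the angles in these arcs form a small connected neighborhood of $x$ in $J_f$. By Lemma \ref{jordan}, $\partial\Delta$ is a Jordan curve.

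The set $X$ of angles whose impressions meet $\partial\Delta$ is compact and infinite. Suppose that $\partial\Delta$ contains no critical point. Then $f$ is injective near $\partial\Delta$, so $t\mapsto dt$ is a homeomorphism of $X$. But a compact metric space with a locally expanding homeomorphism is finite \cite[Lemma 18.8]{Mi}. This is a contradiction.
\end{proof}

Corollary \ref{herman} follows from Lemma \ref{jordan}, the theorem of Ghys, and Theorem A.

\section{Nonexistence of Siegel Hedgehogs}\label{sec:hedgehog}

Assume \eqref{eq:star}, and let $\hat\Delta$ be a Siegel continuum. It is bounded and forward invariant, so it lies in the component of $K_f$ containing $\Delta$. This component is the filled Julia set of a polynomial-like restriction of $f$ (see \cite[\S2]{CR}). Straightening preserves \eqref{eq:star}, so we may assume that $K_f$ is connected.

Suppose that $\hat\Delta\neq\oD$, and let $L$ be a component of $\hat\Delta\setminus\oD$. Since $\hat\Delta$ is a continuum, $L$ accumulates at some point $x\in\partial\Delta$. Choose $k$ so that $f^k(x)$ is regular. As $f$ is injective on $\hat\Delta$ and $f(\oD)=\oD$, the set $f^k(L)$ is a connected subset of $K_f\setminus\oD$.

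Let $P$ be a neighborhood of $f^k(x)$ given by Proposition \ref{neighborhoods}. Then $f^k(L)$ meets $P$ and misses $\partial P$, so it lies in $P$. Since $P$ can be arbitrarily small, $f^k(L)\subset\{f^k(x)\}\subset\oD$. This contradiction proves Theorem B.

\end{document}
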